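\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\avg}{\mathop{\mathrm{avg}}}
\newcommand{\rg}{\rho_\mathrm{g}}
\newcommand{\rl}{\rho_\mathrm{l}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{Proof of gas-liquid coexistence for Lennard-Jones chains
below the Boyle temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A first-order gas-liquid transition is proved for a three-dimensional
fluid of flexible chains of $N$ truncated 12-6 Lennard-Jones particles.
It occurs at every temperature below the Boyle temperature, for all
sufficiently large $N$ and all sufficiently large but finite bond
lengths. The model is translation and rotation invariant, and no
attraction is added between molecules. The coexisting densities are
expressed through the free energy of the monatomic fluid. For long bonds
and long chains, the liquid density tends to a point where the monatomic
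compressibility factor is one, and the gas density is exponentially small
in $N$ with an exactly identified rate. The monatomic transition and the
critical exponents are not obtained.
\end{abstract}

\maketitle

\section{Introduction}

The critical exponents of a fluid describe how its coexistence curve ends.
Any statement about universality therefore presupposes that the curve
exists. Watanabe, Ito, and Hu computed it by molecular dynamics for the
truncated Lennard-Jones (LJ) system, and reported $T_c=1.100(5)$,
$\beta=0.3285(7)$, and $\nu=0.63(4)$~\cite{WIH}. They closed by asking for
the phase diagram of polymer chains, which tells when the chains aggregate.

For chains, the expected picture goes back to Flory~\cite{Flory}. Lifshitz,
Grosberg, and Khokhlov treated particles joined by long bonds in mean-field
theory. They found that the dense phase is fixed by the equation of state of
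the disconnected particles~\cite{LGK}. Wertheim developed a perturbation
theory for chains~\cite{Wertheim}, and Vega and MacDowell studied its
critical temperature for infinite length~\cite{Vega}. Coexistence curves of
LJ chains have also been simulated~\cite{Blas,Silmore}. None of these works
is a proof.

Rigorous results in the continuum are few. Lebowitz and Penrose derived the
van der Waals transition for an attraction of infinite range~\cite{LP}.
Ruelle used the symmetry of the Widom--Rowlinson model~\cite{RuelleWR}, and
Johansson used a slowly decaying tail in one dimension~\cite{Johansson}.
Lebowitz, Mazel, and Presutti reached finite range by replacing the
repulsive core with a four-body force~\cite{LMP}. Recently, He, Jauslin,
Lebowitz, and Peled treated a pair interaction tied to a fixed grid of
boxes~\cite{HJLP}, and Dereudre and Renaud-Chan treated saturated
interactions~\cite{DRC}. Two preprints of OpenAI construct special radial
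pair potentials with a transition, one with a tail
$O(r^{-3-1/32})$~\cite{OpenAI}.

As far as we know, there is no published proof of a transition in a
three-dimensional fluid whose molecules interact only through LJ forces.
One obstacle is that the usual contour methods need a convergent expansion
for each phase, and none is known for a dense LJ phase.

Here we prove such a transition for chains, with exactly the pair potential
of Ref.~\cite{WIH}. This answers the question raised there for long chains
with long bonds, and confirms the prediction of Ref.~\cite{LGK}. We assume
nothing about the structure of the dense phase. Instead, we bound the free
energy of a region by covering space with random copies of it and rejoining
the chains across the cuts. The covering is Matheron's dead leaves
model~\cite{leaves}, and its entropy is estimated by Shearer's
inequality~\cite{Shearer}. The resulting surface bound was suggested by the
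area law for mutual information~\cite{Wolf}. The last step is a
forbidden-gap argument~\cite{BK}, with contours sorted by size as in
Pirogov--Sinai theory~\cite{Zahradnik}.

Section II defines the model and develops the estimates. The limiting
coexistence curve is found in Sec.~II A, block densities are introduced in
Sec.~II B, and the costs of an interface and of a cut are bounded in
Secs.~II C and II D. The theorem is stated and proved in Sec.~III.
Section IV discusses what remains open.

\section{Model system and method of proof}

\subsection{Model system and coexistence curve}

In reduced units, every two particles, bonded or not, interact through
\begin{equation}
V(r)=4\left[r^{-12}-r^{-6}+c_2r^2+c_0\right]\quad(r\le3),
\qquad V(r)=0\quad(r>3),
\end{equation}
where $c_2=6\cdot3^{-14}-3\cdot3^{-8}$ and $c_0=4\cdot3^{-6}-7\cdot3^{-12}$.
We write $H$ for the total pair energy divided by the temperature $T$.

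A molecule is a chain of $N\ge2$ particles. Each bond has Boltzmann weight
$J_b(\mathbf r)=b^{-3}J(\mathbf r/b)$. Here $J$ is a fixed radial Lipschitz
probability density with compact support and $J(0)>0$. An example is the
finitely extensible spring $J\propto(1-r^2/r_0^2)_+^{k}$ with $k\ge1$.
Rescaling $b$ by a constant, we may assume $J>0$ on $[-2,2]^3$. In a
periodic box of side $Lb$, with $L$ an integer, the partition function is
\begin{equation}
\Xi(\mu)=\sum_{n\ge0}\frac{\zeta^n}{n!}\int e^{-H}
\prod_{\text{bonds}}J_b\;\mathrm d^{3Nn}\mathbf r,
\qquad \zeta=e^{N\mu}/N .
\end{equation}
The functions $(Lb)^{-3}\ln\Xi$ are convex and locally bounded, uniformly in
$L$. Let $p(\mu)$ be their limit along any sequence $L\to\infty$ on which
they converge. Our results hold for every such choice. The particle density
is $p'(\mu)$, and a first-order transition is a jump of $p'$.

We need a strong form of stability. Divide space into equal cubic
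\emph{boxes} $\Delta$ of side between $a/2$ and $a$, with occupation numbers
$n_\Delta$. For a small fixed $a$ there are $A,A'>0$ such that
\begin{equation}
H\ge\sum_\Delta\left(An_\Delta^5-A'n_\Delta\right). \label{stab}
\end{equation}
Indeed, if a box holds $n\ge2$ particles, the cubes of their
nearest-neighbor distances in the box sum to $O(a^3)$. By Jensen's
inequality their repulsion is at least a constant times $a^{-12}n^5$. The
total attraction is $O(a^{-3}\sum n_\Delta^2)$, and Eq.~(\ref{stab})
follows.

For $n$ unbonded particles in a cube of volume $v$, let
$Q_v(n)=v^{-n}\int e^{-H}$. We use two classical facts.
First, $-v^{-1}\ln Q_v(n)-f(n/v)\to0$ as $v\to\infty$, uniformly for bounded
$n/v$, with $f$ continuous on $[0,\infty)$~\cite{RuelleBook}. Second, this
excess free energy $f$ is analytic near zero, and
$f(\rho)=B_2\rho^2+O(\rho^3)$ with
$B_2=\frac12\int(1-e^{-V/T})\,\mathrm d\mathbf r$~\cite{virial}.
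By Eq.~(\ref{stab}), $f$ grows at least like $\rho^5$.

Put $h(\rho)=f(\rho)/\rho$ and $h(0)=0$. Let $h_*$ be the minimum of $h$,
and $\rho_*$ its smallest minimizer. Below the Boyle temperature $B_2<0$,
so $h_*<0$. The mean-field grand potential of the chains is
\begin{equation}
g_\mu(\rho)=f(\rho)+\frac\rho N(\ln\rho-1)-\mu\rho .
\end{equation}
For a chosen value $\mu_N$, set $p_0=-\min g_{\mu_N}$ and
$G=\min\{g_{\mu_N}+p_0,\,1+\rho^2\}$. We say that \emph{condition (C)} holds
if there are $0<\rg<r_1<r_2<\rl\le\rl+\delta\le r_3$, with $r_3\ge1$, and
$\gamma_0>0$ such that
\begin{gather*}
\{\rg,\rl\}\subset\{G=0\}\subset\{\rg\}\cup[\rl,\rl+\delta],\\
G\ge\gamma_0\ \text{on }[r_1,r_2],\qquad
G\ge\rho^2\ \text{on }[r_3,\infty).
\end{gather*}
The width $\delta$ is needed because we cannot exclude several dense
minimizers.

\medskip\noindent\textbf{Lemma 1.} \emph{Let $h_*<0$. Then (C) holds for all
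large $N$, with $r_1,r_2,r_3,\gamma_0$ independent of $N$. As $N\to\infty$,
$\mu_N\to h_*$, $N^{-1}\ln\rg\to h_*$, $\rl\to\rho_*$, and $\delta\to0$.}

\noindent\emph{Proof.} Choose $\rho_1>0$ so that $f$ is analytic and
$h>h_*/2$ on $[0,\rho_1]$. Let $m_-$ and $m_+$ be the minima of $g_\mu$ on
$[0,\rho_1]$ and $[\rho_1,\infty)$, and let $|\mu-h_*|\le|h_*|/4$. On the
first interval, $g_\mu\ge\rho\,[\,|h_*|/4+(\ln\rho-1)/N\,]$. Hence $m_-<0$
is exponentially small in $N$, and so are the corresponding minimizers. At
such densities $g_\mu''>0$. The minimizer $\rg$ is therefore unique, and
$N^{-1}\ln\rg=\mu-f'(\rg)$.

As $N\to\infty$, $m_+$ tends to $\min_{\rho\ge\rho_1}\rho(h-\mu)$, which
changes sign at $\mu=h_*$. Thus $m_+=m_-$ at some $\mu_N\to h_*$. For any
dense minimizer $\rho$, comparing $g_{\mu_N}(\rho)/\rho$ with
$g_{\mu_N}(\rho_*)/\rho_*$ gives
\[
h(\rho)-h_*+N^{-1}\ln(\rho/\rho_*)\le|m_-|/\rho_*=o(1/N).
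\]
This implies $\limsup\rho\le\rho_*$ and $h(\rho)\to h_*$. Since $\rho_*$ is
the smallest minimizer of $h$, we get $\rho\to\rho_*$. Finally,
$g_{\mu_N}+p_0\to\rho(h-h_*)$ locally uniformly, and the limit is positive
on $(0,\rho_*)$. Take $r_1=\rho_*/3$, $r_2=2\rho_*/3$, and $r_3$ large.
\done

We assume (C) for the rest of Sec.~II. A constant is called \emph{uniform}
if it depends only on $J,r_1,r_2,r_3,\gamma_0$. The numbered constants
$C_0,C_1,\dots$ and $\gamma_1,\gamma_2$ are uniform. Constants $C$ and
$C_\varepsilon$ may also depend on $N$ and $T$. None of them depends on $b$,
$L$, or the integers $q$ and $M$ introduced below.

\subsection{Block densities}

Divide the system into $L^3$ \emph{cubes} $x$ of volume $K=b^3$. Divide each
cube into $q^3$ \emph{cells} $i$ of volume $v=K/q^3$, and each cell into
boxes. All statements below hold for $|\mu-\mu_N|\le2$, with $q$ large, then
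$b$ large, then $L$ large. Distances between cubes are taken in the maximum
norm, in units of $b$. Fix an integer $R\ge1$ such that a bond can only join
cubes at distance at most $R$.

Define the symmetric stochastic matrix
\[
P(i,i')=s_q^{-1}\,v\sup_{\mathbf r\in i,\,\mathbf r'\in i'}
J_b(\mathbf r-\mathbf r'),\qquad s_q=1+O(1/q).
\]
The function $q^3P$ is uniformly Lipschitz in units of $b$. It has a uniform
positive lower bound when the two cells lie in equal or adjacent cubes.

The \emph{type} of a chain is its sequence of cells $\tau=(i_1,\dots,i_N)$.
Only types with $P_\tau=\prod_kP(i_k,i_{k+1})>0$ occur. A type is
\emph{regular} if $\inf J_b\ge(1-q^{-1/2})\sup J_b$ on each of its
consecutive pairs of cells. On a pair violating this, $\sup J=O(q^{-1/2})$.
So the irregular types through a given cell have total weight
$\sum P_\tau\le Cq^{-1/2}$. Types inside one cube are regular.

A \emph{slot} $(\tau,k)$ is located in the cell $i_k$. It holds the $k$th
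particles of the chains of type $\tau$. Let $\langle\cdot\rangle_i$ be the
average over the slots in $i$ with the probabilities $P_\tau/N$. If the slot
holds $m_{\tau k}$ particles, put
\[
u_{\tau k}=\frac{Nm_{\tau k}}{vP_\tau},\qquad
\rho_i=\langle u\rangle_i,\qquad
I_i=\frac1N\langle\Psi(u,\rho_i)\rangle_i,\qquad
\Psi(u,\rho)=u\ln\frac u\rho-u+\rho .
\]
Then $\rho_i$ is the density in the cell, and
$\rho_x=\avg_{i\in x}\rho_i$ is the density in the cube. With
$U_x=K^{-1}\sum_{\Delta\subset x}n_\Delta^5$, define the \emph{excess} $e_x$
and an error term $\alpha_x$ by
\begin{equation}
e_x=\avg_{i\in x}\,[G(\rho_i)+I_i]+b^{-1/4}U_x,\qquad
\alpha_x=Kb^{-1/2}(1+U_x)\le Kb^{-1/4}(1+e_x). \label{excess}
\end{equation}

The term $\alpha_x$ absorbs the LJ forces near cell faces. Only $O(qb^2)$
boxes of $x$ lie within a length $7$ of a cell face. By H\"older's
inequality, their sum $\sum n_\Delta^2$ is at most
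$CK(q/b)^{3/5}U_x^{2/5}=o(\alpha_x)$. The attraction between two boxes is at
most $C(n_\Delta^2+n_{\Delta'}^2)$. In particular, the part $H_{xy}$ of $H$
acting between two touching cubes satisfies
\[
W_{xy}:=H_{xy}+(\alpha_x+\alpha_y)/26\ge0 .
\]

We now write the fluid exactly as a lattice system. The state of a cube
consists of a finite set of points for each of its slots, together with
$N-1$ permutations of $m_{\tau1}$ objects for each type starting in the
cube. Its a priori measure $\lambda$ is the product of three factors:
\begin{itemize}
\item for each slot with $m$ points, $w_\tau(m)\,\mathrm d^{3m}\mathbf r/m!$,
where
$w_\tau(m)=(m!)^{1-1/N}(\zeta s_q^{N-1}P_\tau v^{1-N})^{m/N}$;
\item the uniform probability on the permutations;
\item $e^{\alpha_x-H_x}$, where $H_x$ is the part of $H$ inside the cube.
\end{itemize}
If $m_{\tau1}=\dots=m_{\tau N}$, the permutations join the lexicographically
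ordered points into chains. In that case let $\chi_\tau\in[0,1]$ be the
product of $J_b/\sup J_b$ over their bonds, each supremum being taken over
the corresponding pair of cells. Otherwise let $\chi_\tau=0$. There are
$(m!)^{N-1}$ ways to form the chains, so
\begin{equation}
\Xi=\int\prod_x\mathrm d\lambda_x\prod_{\{x,y\}}e^{-W_{xy}}
\prod_\tau\chi_\tau . \label{lattice}
\end{equation}
All interaction factors here are at most one. We call a configuration
\emph{consistent} if every $\chi_\tau$ is positive.

For a cell with $n$ particles, Stirling's formula gives
\begin{equation}
\ln\prod_{\text{slots}}\frac{v^mw_\tau(m)}{m!}
\simeq-v\Big\langle\frac uN(\ln u-1)-\mu'u\Big\rangle_i
=-v\Big[\frac{\rho_i}N(\ln\rho_i-1)-\mu'\rho_i+I_i\Big], \label{stirling}
\end{equation}
where $\mu'=\mu+(1-1/N)\ln s_q$. The left side is at most the right side.
They differ by $O(\ln(2+n))$ at fixed $q$.

\medskip\noindent\textbf{Lemma 2.} \emph{For each $\mu$,
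$p(\mu)\to-\min g_\mu$ as $b\to\infty$. Given $\eta>0$, for $\mu$ near
$\mu_N$ and large $q$ and $b$,}
\begin{equation}
\int e^{Ke_x}\,\mathrm d\lambda\le e^{K(p_0+\eta)},\qquad
p(\mu)\ge p_0-\eta . \label{onecube}
\end{equation}

\noindent\emph{Proof.} Dropping the energy between cells costs at most
$\alpha_x$. By Eq.~(\ref{stab}), the terms containing $U_x$ are at most
$t\sum_i(H_i+A'n_i)$ with $t=O(b^{-1/4})$. Here $H_i$ and $n_i$ are the
energy and particle number of a cell. H\"older's inequality and
$H_i\ge-A'n_i$ give
$v^{-n}\int e^{-(1-t)H}\le Q_v(n)^{1-2t}e^{tA'n}$.

Fix the slot counts of a cell. The term $I_i$ in $e_x$ cancels against
Eq.~(\ref{stirling}). For bounded $\rho_i$ the cell therefore contributes at
most $\exp\{-v[g_{\mu'}(\rho_i)-G(\rho_i)-o(1)]\}$. For large $\rho_i$ it
contributes at most $e^{-n_i}$, by Eq.~(\ref{stab}) and $G\le1+\rho^2$. The
number of count vectors is polynomial in $n_i$. This proves the first bound.
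Omitting $e^{Ke_x}$, the same computation gives
$\limsup_bp(\mu)\le-\min g_{\mu'}$ for any $\mu$.

For the lower bound, let $\rho$ minimize $g_\mu$. Take
$\lfloor v\rho P_\tau/N\rfloor$ chains of each regular type and no others.
Keep all particles farther than $3/2$ from the cell faces. Then different
cells do not interact, and each bond contributes at least $1-q^{-1/2}$ to
$\chi_\tau$. As $b\to\infty$ and then $q\to\infty$, we have $\rho_i\to\rho$
and $I_i\to0$. Hence $\liminf_bp(\mu)\ge-\min g_\mu$. Convexity makes the
convergence locally uniform in $\mu$. \done

\subsection{Cost of an interface}

Give a cube the label $\sigma_x=+$ if $\rho_x\ge(r_1+r_2)/2$, and
$\sigma_x=-$ otherwise. It is essential that the next bound does not
deteriorate with $N$.

\medskip\noindent\textbf{Lemma 3.} \emph{There is a uniform $\gamma_1>0$ with
the following property. In a consistent configuration, if a set $X$ of cubes
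contains $n$ nearest-neighbor pairs with unlike labels, then the sum of
$e_x$ over the cubes within distance $NR$ of $X$ is at least $\gamma_1n$.}

\noindent\emph{Proof.} Let $n(\tau)=P_\tau u_\tau/N$ be the number of chains
of type $\tau$ divided by $v$. Write $n_j$ and $n_{jj'}$ for its marginals
on $i_j$ and $(i_j,i_{j'})$. For $|j-j'|=1$ put
\[
\kappa_{jj'}(i)=\sum_{i'}\Psi\big(n_{jj'}(i,i'),\,n_j(i)P(i,i')\big).
\]
We have
$I_i=N^{-1}\sum_k\sum_{\tau:i_k=i}\Psi(n(\tau),\rho_iP_\tau/N)$. The inner
sum is at least $n_k(i)$ times the relative entropy of the chain, given
$i_k=i$, with respect to the random walk $P$. By the chain rule, this entropy
is a sum of nonnegative terms, one for each bond directed away from $k$.

Let $X'$ be the $R$-neighborhood of $X$. Sum over $i$ within distance $NR$ of
$X$, and keep only the steps that start in $X'$. This includes every history
leading to such a step. By convexity, forgetting the history lowers the
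entropy. So each bond $j\to j'$ directed away from $k$ contributes at least
$\sum_{i\in X'}\kappa_{jj'}(i)$.

Give each index $j'$ a parent $j$, equal to $j'-1$ if $j'>N/2$ and to $j'+1$
otherwise. The bond $j\to j'$ is directed away from $k$ for at least a third
of the values of $k$. With $\kappa=\sum_{j'}\kappa_{jj'}$, we obtain
\begin{equation}
\sum_{i\in X'}\kappa(i)\le3\sum_{i\text{ within }NR\text{ of }X}I_i .
\label{kappa}
\end{equation}

Put $t(i)=\sum_{j'}n_j(i)\le2\rho_i$ and $\Phi=\sum_{j'}n_{jj'}$, where $j$
is again the parent of $j'$. The row sums of $\Phi$ are $t(i)$ and its column
sums are $\rho_{i'}$. Pinsker's inequality gives
$\sum_{i'}|\Phi(i,i')-t(i)P(i,i')|\le\sqrt{2t(i)\kappa(i)}$.

For an unlike pair $x,y$, let $z$ be the sum of $q^{-3}[G(\rho_i)+\kappa(i)]$
over the cells within distance $R$ of the pair. Suppose $z\le1$. Then the
sum of $q^{-3}\rho_i$ over these cells is uniformly bounded. Hence
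$\bar\rho=tP$ is uniformly Lipschitz on $x\cup y$, and the mean of
$|\rho_i-\bar\rho_i|$ there is $O(\sqrt z)$, uniformly.

If $z$ is small, the unlike labels force $\bar\rho$ to pass close to
$(r_1+r_2)/2$. It then lies in the middle half of $[r_1,r_2]$ on a uniformly
positive fraction of the cells. On at least half of these cells,
$\rho_i\in[r_1,r_2]$ and $G\ge\gamma_0$. So $z$ has a uniform positive lower
bound. Summing over the pairs and using Eq.~(\ref{kappa}) finishes the proof.
\done

Next we show that a small excess makes the system nearly homogeneous. Let
$\tilde\rho_x=\rg$ if $\sigma_x=-$. If $\sigma_x=+$, let $\tilde\rho_x$ be
the point of $[\rl,\rl+\delta]$ nearest to $\rho_x$. For $x$ in a set $S$ of
cubes, define
\[
d_x=\avg_{i\in x}\langle\Psi(u,\tilde\rho_x)\rangle_i,\qquad
D_x^S=e_x+d_x+\sum_{y\in S,\,y\sim x}|\tilde\rho_x-\tilde\rho_y|,\qquad
\bar e_x=e_x+\sum_{y\sim x}e_y,
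\]
where $\sim$ denotes nearest neighbors.

\medskip\noindent\textbf{Lemma 4.} \emph{For every $\varepsilon>0$,
consistent configurations satisfy
$D_x^S\le\varepsilon+C_\varepsilon\bar e_x$.}

\noindent\emph{Proof.} Since
$d_x=\avg_i[NI_i+\Psi(\rho_i,\tilde\rho_x)]$, we have
$D_x^S\le C(1+e_x)$. It remains to show that $D^S_x\to0$ as $\bar e_x\to0$,
uniformly in $q$ and $b$. Use $\Psi(u,\rho)\ge(\sqrt u-\sqrt\rho)^2$,
$u_{\tau1}=u_{\tau2}$, and the lower bound on $q^3P$. For $y\sim x$ they give
\[
\avg_{i,i'\in x\cup y}(\sqrt{\rho_i}-\sqrt{\rho_{i'}})^2\le C\bar e_x .
\]
The mean of $G(\rho_i)$ is also small. So on most cells of $x\cup y$,
$\rho_i$ is close to a single zero of $G$. The mean of $\rho_i^2$ is bounded,
which gives uniform integrability. Hence $\tilde\rho_x$ and $\tilde\rho_y$
approach that zero, and $d_x\to0$. \done

\subsection{Cost of a cut}

For a set $S$ of cubes, let $\partial_\ell S$ be its cubes within distance
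$\ell$ of the complement, and $|\partial S|$ its number of boundary faces.
Put $r=4NR$. Fix a reference density $\hat\rho\in\{\rg,\rl\}$ and write
$\delta_x=|\tilde\rho_x-\hat\rho|$.

Let $Z(S)$ be the integral (\ref{lattice}) over the cubes of $S$, keeping
only the interaction factors inside $S$, and inserting a factor
$e^{-K\Pi_S}$ with
\begin{equation}
\Pi_S=C_0\sum_{x\in\partial_{2R}S}\delta_x
+\sum_{x\in\partial_rS}\left(\varepsilon+C_\varepsilon D_x^S\right).
\label{penalty}
\end{equation}
Chains that cross the boundary are thus left broken.

\medskip\noindent\textbf{Lemma 5.} \emph{There is a uniform $C_0$, and for
each $\varepsilon>0$ a constant $C_\varepsilon$, such that for large $q$ and
$b$ every partition of the cubes into pieces $S_1,S_2,\dots$ satisfies
$\prod_jZ(S_j)\le\Xi$.}

\noindent\emph{Proof.} We keep almost all particle positions and change only
the bonds near the cuts.

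Let $\Gamma=\bigcup_j\partial_RS_j$, and let $\Lambda$ be its
$NR$-neighborhood. Write $D_x$ for $D_x^{S_j}$ when $x\in S_j$. Let
$\mathcal R$ be the set of types that meet $\Gamma$ or lie inside one cube of
$\Lambda$. These types are contained in $\Lambda$. We drop their factors
$\chi_\tau\le1$ and call the particles in their slots \emph{free}. Every
other type lies inside one piece and is left unchanged.

In each cube of $\Gamma$, delete the particles within a length $3$ of the
cube's faces. They are all free, and afterwards different pieces exert no LJ
forces on each other. Let $va_i$ be the number of free particles that remain
in cell $i$.

\emph{Step 1: a model distribution of chains.} Write
$\tilde\rho_i=\tilde\rho_x$ for $i\in x$, and put
$t_i=\sum_{i'}P(i,i')(\tilde\rho_i-\tilde\rho_{i'})_+$. For $i\in x$ define
\[
\tilde\rho_i\tilde P(i,i')=P(i,i')\min(\tilde\rho_i,\tilde\rho_{i'})
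+\mathbf 1_{\{i'\in x\}}\frac{t_it_{i'}}{\sum_{i''\in x}t_{i''}},
\]
with $0/0=0$. This is a Metropolis walk whose rejected steps are spread over
the cube. It is stochastic and reversible with respect to $\tilde\rho$.

For each cube $y$, the function $i\mapsto\sum_{i'\in y}P(i,i')$ on $x$ either
vanishes or has a uniformly positive mean. So the maximum of $t_i$ on $x$ is
at most a uniform multiple of its mean. It follows that
$\tilde P(i,i')/P(i,i')\le1+C_1t_i/\tilde\rho_i\le1+C_1$. The relative
entropy of one step from $i$ is therefore at most $C_1o_x/\tilde\rho_x$,
where $o_x$ is the maximum of $|\tilde\rho_x-\tilde\rho_y|$ over $y$ within
distance $R$ of $x$.

Put $u^*_\tau=\tilde\rho_{i_1}\prod_k\tilde P(i_k,i_{k+1})/P_\tau$. By
reversibility, for every $k$ this equals $\tilde\rho_{i_k}$ times the product
of $\tilde P/P$ over the bonds directed away from $k$. Thus
$\langle u^*\rangle_i=\tilde\rho_i$ and $u^*\le C$. The chain rule and
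stationarity give
\begin{equation}
\frac1N\sum_{x\in\Lambda}\avg_{i\in x}
\langle\Psi(u^*,\tilde\rho_x)\rangle_i
\le C_1\sum_{x\text{ within }NR\text{ of }\Lambda}o_x . \label{metro}
\end{equation}
The factor $1/N$ has canceled the number of steps. For $x\in\Gamma$, bound
$o_x$ by the sum of $\delta_y$ over $y$ within distance $R$. For
$x\notin\Gamma$ this neighborhood lies in one piece, and we bound $o_x$ by
the sum of $D_y$ over it. So Eq.~(\ref{metro}) has the form of
Eq.~(\ref{penalty}), with $C_0$ uniform.

\emph{Step 2: matching the free particles.} Let
$a^*_i=\langle u^*\mathbf 1_{\mathcal R}\rangle_i$. For regular
$\tau\in\mathcal R$ set
\[
u^{(1)}_\tau=u^*_\tau\min_k\min(1,a_{i_k}/a^*_{i_k}),
\]
and set $u^{(1)}=0$ otherwise. The leftover density is
$l_i=a_i-\langle u^{(1)}\rangle_i\ge0$. For $\tau$ inside a cube
$x\in\Lambda$ set
\[
P_\tau u^{(2)}_\tau=\prod_kl_{i_k}\Big/\Big(\sum_{i\in x}l_i\Big)^{N-1},
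\]
and set $u^{(2)}=0$ otherwise. Then $\langle u^{(2)}\rangle_i=l_i$. Let
$u'=u^{(1)}+u^{(2)}$ on $\mathcal R$, and $u'=u$ elsewhere. These counts agree
along each type and use exactly the remaining particles.

Fix $x\in\Lambda$ and write $\|\cdot\|=\avg_{i\in x}\langle|\cdot|\rangle_i$.
Let $\bar D$ be the sum of $D_y$ within distance $2NR$ of $x$, and put
$\vartheta=\bar D+\bar D^{1/2}+q^{-1/2}$. The definition of $d_x$ gives
$\|u-\tilde\rho_x\|\le C\vartheta$. A type outside $\mathcal R$ avoids
$\Gamma$, so $|u^*_\tau-\tilde\rho_x|\le C\bar D$ if it meets $x$. The deleted
density is at most $\alpha_x/K\le C\vartheta$. Together these give
$\avg_i|a_i-a_i^*|\le C\vartheta$. The same bound holds in every cube of
$\Lambda$ within distance $NR$ of $x$. Consequently
\[
\|(u^*-u^{(1)})\mathbf 1_{\mathcal R}\|\le Cq^{-1/2}
+Nq^{-3}\!\!\sum_{i\text{ within }NR\text{ of }x}\!\!(a^*_i-a_i)_+
\le C\vartheta,\qquad
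\bar l:=\|u^{(2)}\|\le C\vartheta .
\]
Since $u^{(1)}\le u^*\le C$, uniform continuity and convexity give, on
$\mathcal R$,
\[
\Psi(u',\tilde\rho_x)\le\Psi(u^*,\tilde\rho_x)+\varepsilon
+C_\varepsilon|u^*-u^{(1)}|+u^{(2)}(C+\ln_+u^{(2)}).
\]
The lower bound on $q^3P$ gives
$u^{(2)}_\tau\le C\bar l\prod_k(l_{i_k}/\bar l)$. So the mean of the last term
is at most
$C[\bar l+\bar l\ln_+(1/\bar l)+\avg_il_i\ln_+l_i]$. Here
$\bar l\ln_+(1/\bar l)\le\varepsilon+C_\varepsilon\bar l$. Also
$l_i\ln_+l_i\le C[l_i+\Psi(\rho_i,\tilde\rho_x)]$, because $l_i\le\rho_i$.
The types outside $\mathcal R$ contribute at most $d_x$. After renaming
$\varepsilon$ and taking $q$ large, we have
\begin{equation}
\|\Psi(u',\tilde\rho_x)\|\le\|\Psi(u^*,\tilde\rho_x)\|
+\varepsilon+C_\varepsilon\bar D . \label{rewire}
\end{equation}

\emph{Step 3: comparing weights.} Fix the slot counts in
$\bigcup_j\partial_rS_j$ and the numbers of deleted particles in each cell.
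These data determine $u'$. Round the new chain counts down to integers and
delete the unused free particles. At fixed $q$ there are boundedly many of
these per cube. We compare the contribution of the data to $\prod_jZ(S_j)$
with the contribution of the new counts to $\Xi$.

The following changes each cost at most $C\alpha_x$ per cube in the exponent.
\begin{itemize}
\item The attraction of the deleted particles is lost. Near the faces this
was bounded in Sec.~II B. A particle deleted in rounding feels at most
$C\max n_\Delta\le C\max_y(KU_y)^{1/5}$, over the nearby boxes and cubes.
\item The terms $(\alpha_x+\alpha_y)/26$ are restored across the cuts.
\item The deleted particles are integrated out. If $z$ of the $n$ free
particles of a cell lie in the face layer of volume $v'$, they give
$\binom nz(v')^z\le v^ze^{nv'/v}$, where $v'/v=O(q/b)$. Each other deleted
particle gives at most $v$. These powers of $v$ are the ones in
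Eq.~(\ref{stirling}).
\item Rounding and Stirling's formula give logarithmic errors.
\end{itemize}
The new types are regular, so their factors $\chi_\tau$ cost at most
$2q^{-1/2}K\rho_x\le K(\varepsilon+d_x)$ per cube.

Finally, the function averaged in Eq.~(\ref{stirling}) is
$\Psi(u,\tilde\rho_x)/N$ plus an affine function of $u$ with bounded slope.
The affine part changes only through the deleted particles, and costs at most
$C\alpha_x$. The rest costs at most
$(K/N)\|\Psi(u',\tilde\rho_x)\|$ per cube of $\Lambda$.

By Eqs.~(\ref{excess}), (\ref{metro}), and (\ref{rewire}), the penalty pays
for all these costs and leaves a spare factor $e^{-\alpha_x}$ for each cube of
$\bigcup_j\partial_rS_j$. The number of possible data in a cube is polynomial
in its particle number, while $\alpha_x\ge b^{5/2}(1+\rho_x^5/C)$. So the
spare factors sum to at most one over all data. \done

Let $E$ be an event whose contribution $\Xi(E)$ to Eq.~(\ref{lattice}) is
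positive. Let $\pi$ be the Gibbs measure conditioned on $E$, with expectation
$\E$ and marginals $\pi_X$. Define the free energy of a set $X$ of cubes by
\[
F(X)=\E\ln\frac{\mathrm d\pi_X}{\mathrm d\lambda^X}+\sum_{x\in X}\E\psi_x,
\qquad
\psi_x=\frac12\sum_yW_{xy}-\sum_{\tau:\,i_1\in x}\ln\chi_\tau\ge0 .
\]
For the whole system, $F=-\ln\Xi(E)$. The function $F$ is superadditive over
disjoint sets, because $\lambda^X$ is a product measure.

\medskip\noindent\textbf{Lemma 6.} \emph{Given $\varepsilon>0$, for large $q$
and $b$, every nonempty $X$ and every $t\in[0,1]$ satisfy}
\begin{align}
-F(X)&\le\frac{|X|}{L^3}\ln\Xi(\mu+t)-tK\sum_{x\in X}\E\rho_x
+K\,\E\,\mathcal E(X), \label{cover}\\
\mathcal E(X)&=C_2\Big[\sum_{\partial_{2R}X}\delta_x
+|\partial X|\avg_X\delta_x\Big]+\varepsilon|\partial X|
+C_\varepsilon\Big[\sum_{\partial_rX}\bar e_x
+|\partial X|\avg_X\bar e_x\Big]. \nonumber
\end{align}

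\noindent\emph{Proof.} Put $\theta=|X|/L^3$. Take independent uniform
translates of $X$ until they cover the torus. Let $S_j$ be the part of the
$j$th translate that was not covered earlier, translated back into $X$. Each
$x\in X$ belongs on average to $\sum_j(1-\theta)^{j-1}=1/\theta$ of the sets
$S_j$.

Suppose $x\in\partial_\ell S_j$ but $x\notin\partial_\ell X$. Then an earlier
translate covered some cube $y$ within distance $\ell$ of $x$, while none
covered $x$. A given translate covers $y$ and misses $x$ with probability at
most $3\ell|\partial X|/L^3$. Since $\sum_j(j-1)(1-\theta)^{j-2}=\theta^{-2}$,
the mean number of $j$ with $x\in\partial_\ell S_j$ is at most
\begin{equation}
\theta^{-1}\Big[\mathbf 1_{\{x\in\partial_\ell X\}}
+3\ell(2\ell+1)^3|\partial X|/|X|\Big]. \label{count}
\end{equation}

Apply Lemma 5 at $\mu+t$, and use $\pi_{S_j}$ as a trial state in $Z(S_j)$.
The interactions inside $S_j$ are at most $\sum_{S_j}\psi_x$. The Gibbs
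variational principle gives
\[
\ln\Xi(\mu+t)\ge\sum_j\Big[-F(S_j)+tK\sum_{x\in S_j}\E\rho_x
-K\,\E\,\Pi_{S_j}\Big].
\]
Order the cubes of $X$. The chain rule writes $F(X)=\sum_{x\in X}F_x$, where
$F_x$ is $\E\psi_x$ plus the relative entropy of cube $x$ given the earlier
cubes. Conditioning on fewer cubes lowers that relative entropy. Hence
$F(S)\le\sum_{x\in S}F_x$ for every $S\subset X$. Now average over the
translates, multiply by $\theta$, and bound the penalties by Lemma 4 and
Eq.~(\ref{count}). Since $|\partial_rX|\le C|\partial X|$, this gives
Eq.~(\ref{cover}) after renaming $\varepsilon$. \done

\section{Results}

\noindent\textbf{Theorem.} \emph{Let $T$ satisfy $h_*<0$. This holds whenever
$B_2<0$, and in particular for all $0<T\le2.4$. There is $N_0(T,J)$ such
that, for every $N\ge N_0$ and every $b\ge b_0(T,J,N)$, the density $p'$
jumps at some $\mu_b$ from a value $\rho_-$ to a larger value $\rho_+$.
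As $b\to\infty$,}
\begin{equation}
\mu_b\to\mu_N,\qquad\rho_-\to\rg,\qquad
\mathrm{dist}(\rho_+,[\rl,\rl+\delta])\to0, \label{limits}
\end{equation}
\emph{with the quantities of Lemma 1. Consequently}
\begin{equation}
\lim_{N\to\infty}\limsup_{b\to\infty}|\rho_+-\rho_*|=0,\qquad
\lim_{N\to\infty}\lim_{b\to\infty}\frac1N\ln\rho_-=h_* . \label{curve}
\end{equation}
\emph{The jump and Eq.~(\ref{limits}), with $\delta=0$, also hold for any
$N\ge2$ and $T$ at which some $g_{\mu_N}$ has exactly two minimizers.}

\medskip\noindent\emph{Proof.} We show that condition (C) suffices whenever
$\delta\le\delta_0$, where $\delta_0>0$ is uniform. By Lemma 1 this covers all
large $N$. It also covers the case of two minimizers.

Fix a small $\xi>0$. We claim that for large $b$ there is no $\mu$ at which
$p$ is differentiable with
\begin{equation}
p'(\mu)\in[\rg+\xi,\ \rl-\xi]. \label{gap}
\end{equation}
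Suppose there is one. By Lemma 2 and convexity, it is as close to $\mu_N$ as
we wish when $b$ is large. The parameters are chosen in the following order:
first the uniform constants $\gamma_2$ and $\delta_0$, and then, given $N$
and $\xi$, the numbers $\varepsilon,M,\omega,\eta,q,b$.

\emph{Typical configurations.} Differentiability and Eq.~(\ref{onecube})
imply, by the exponential Chebyshev inequality, that
\begin{equation}
\big|\avg_x\rho_x-p'(\mu)\big|\le\xi/4,\qquad\avg_xe_x\le3\eta
\label{typical}
\end{equation}
with probability tending to one as $L\to\infty$. We consider only such
configurations. By Lemma 4, $\avg_x|\rho_x-\tilde\rho_x|\to0$ as $\eta\to0$.
So each label occupies at least a fraction $\theta_0=\xi/(2r_3)$ of the cubes.

\emph{Contours.} Group the cubes into $\mathcal N$ \emph{blocks} of side
$M\ge4r$, allowing sides $M+1$ if $M$ does not divide $L$. A block is
\emph{hot} if its total excess exceeds $\gamma_2M^2$. It is \emph{bad} if it
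lies within two blocks of a hot one, and \emph{good} otherwise.

Consider the $3^3$ blocks centered on a good block. By Lemma 3 they contain
$n\le125\gamma_2M^2/\gamma_1$ unlike pairs. By the isoperimetric inequality in
a box, the rarer label occurs there at most
\begin{equation}
C_3n^{3/2}\le C_4\gamma_2^{3/2}M^3 \label{minority}
\end{equation}
times. Give the good block the majority sign. For small $\gamma_2$, touching
good blocks have the same sign. Also $n^{3/2}\le CMn$, and the whole system
has at most $3\eta L^3/\gamma_1$ unlike pairs. Hence all but a fraction
$CM\eta$ of the cubes lie in a good block and carry its sign.

A \emph{contour} is a connected component of the bad blocks, where blocks
sharing a corner are connected. Its \emph{size} is its diameter in blocks plus
one. Let $k_0$ be a large integer, chosen after $b$. Let $k$ be the smallest
integer below $k_0$ for which there are more than $\omega k^{-5}\mathcal N/2$
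contours of size $k$. If there is none, put $k=k_0$. The bounding boxes of the
contours of size less than $k$ then contain at most $\omega\mathcal N$ blocks.
Let $\mathcal B$ be the set of blocks in contours of size at least $k$.

We erase the smaller contours as follows. Give all bad blocks the sign $+$.
Every face between opposite signs then borders a contour. Faces that share an
edge border the same contour, so the faces of each contour form a closed
surface modulo two. For a contour of size less than $k$, this surface encloses
a subset of its bounding box. Flip the signs on each such subset.

The resulting sign $\phi$ changes only across faces that border $\mathcal B$.
A contour in $\mathcal B$, together with the blocks touching it, lies on one
side of each erased surface. It is too large to lie inside. Therefore the
blocks touching $\mathcal B$ are good and keep their original signs.

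\emph{The Peierls bound.} Let $E$ be the event that Eq.~(\ref{typical}) holds
and that $k$, $\mathcal B$, and the restriction of $\phi$ to the complement of
$\mathcal B$ take given values. For $1\le\ell\le M/4$, let $Y$ be the set of
cubes within distance $\ell$ of $\mathcal B$. Let $X_\pm$ be the remaining
cubes with $\phi=\pm$. Then
\[
|Y|\le8M^3|\mathcal B|,\qquad|\partial X_\pm|\le24M^2|\mathcal B| .
\]
At least $|\mathcal B|/125$ blocks of $\mathcal B$ are hot. The variational
principle, $\psi_x\ge0$, and Eq.~(\ref{onecube}) give
\begin{equation}
-F(Y)\le K\,[p(\mu)+2\eta]\,|Y|-K\gamma_2M^2|\mathcal B|/125 .
\label{gain}
\end{equation}

Apply Lemma 6 to $X_+$ with $\hat\rho=\rl$, and to $X_-$ with $\hat\rho=\rg$.
In each case $\delta_x\le\delta$ if $x$ carries the sign of its set, and
$\delta_x\le r_3$ otherwise. The set $X_\pm$ differs from $\{\sigma_x=\pm\}$
in at most $C(\omega+M\eta)L^3$ cubes. So for small $\omega$ and $\eta$,
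\[
|X_\pm|\ge\theta_0L^3/2,\qquad\avg_{X_+}\rho_x\ge\rl-\xi/2,\qquad
\avg_{X_\pm}\delta_x\le\delta+o(1),\qquad\avg_{X_\pm}\bar e_x=o(1),
\]
where $o(1)\to0$ as $\omega,\eta\to0$ at fixed $M$.

The cubes of $\partial_{2R}X_\pm$ and $\partial_rX_\pm$ have distance from
$\mathcal B$ in $(\ell,\ell+2R]$ and $(\ell,\ell+r]$, respectively. They lie
in the good blocks that touch $\mathcal B$. We average over $\ell$, using
Eq.~(\ref{minority}) and the bound on the excess near a good block. This gives
an $\ell$ for which
\[
\E\,[\mathcal E(X_+)+\mathcal E(X_-)]\le M^2|\mathcal B|
\left[C_5(\delta+\gamma_2^{3/2})+48\varepsilon+C_\varepsilon/M+o(1)\right].
\]
The constant $C_5$ is uniform. We can thus choose $\gamma_2$, and then
$\delta_0$, independently of $N$, so that
$C_5(\delta_0+\gamma_2^{3/2})\le\gamma_2/500$. We then choose
$\varepsilon,M,\omega,\eta$ so that the other terms in the bracket, together
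with the term $16M\eta$ from Eq.~(\ref{gain}), add up to at most
$\gamma_2/500$.

By Eq.~(\ref{gap}) there is $t\in(0,1]$ with
$p(\mu+t)\le p(\mu)+t(\rl-3\xi/4)$. Use this $t$ for $X_+$, and $t=0$ for
$X_-$. Superadditivity of $F$ now yields
\begin{equation}
\ln\Xi(E)\le KL^3\,[p(\mu)-\epsilon_0+o_L(1)]-\Theta|\mathcal B|,
\qquad\epsilon_0=\frac{t\xi\theta_0}8,\quad\Theta=\frac{\gamma_2KM^2}{250}.
\label{peierls}
\end{equation}
Here $o_L(1)\to0$ as $L\to\infty$, uniformly in $E$.

\emph{Summation.} Given $\mathcal B$, there are at most
$2\cdot2^{6|\mathcal B|}$ choices of $\phi$. Each contour in $\mathcal B$ has
at least $k$ blocks, and at most $C^n$ connected sets of $n$ blocks contain a
given block. For large $b$, therefore,
\[
\sum_{\mathcal B,\phi}e^{-\Theta|\mathcal B|/2}
\le2\exp\left(\mathcal Ne^{-\Theta k/4}\right).
\]
If $k<k_0$, then $|\mathcal B|\ge\omega k^{-5}\mathcal N/2$. For large $b$ we
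have $\Theta\omega k^{-5}/4\ge e^{-\Theta k/4}$ for all $k\ge1$. Hence
$\sum e^{-\Theta|\mathcal B|}\le2$ for each $k<k_0$. For $k=k_0$ the sum is
at most $2e^{\epsilon_0KL^3/2}$ if $k_0$ is large. The events $E$ together
have probability tending to one. So Eq.~(\ref{peierls}) gives
$p(\mu)\le p(\mu)-\epsilon_0/2$, a contradiction. The claim is proved.

The derivative $p'$ is monotone and exists on a dense set. By Lemma 2 it takes
values on both sides of the interval in Eq.~(\ref{gap}). It must therefore
jump across that interval at a single point $\mu_b$, and $\mu_b\to\mu_N$. By
convexity, all limit points of $\rho_\pm$ are subgradients of $-\min g_\mu$ at
$\mu_N$, so they lie in $[\rg,\rl+\delta]$. Since $\xi$ is arbitrary,
Eq.~(\ref{limits}) follows. Lemma 1 then gives Eq.~(\ref{curve}).

It remains to check the stated temperature range. From
$1-e^{-V/T}\le\min(1,V/T)$,
\[
\frac{B_2}{2\pi}\le\frac{0.94^3}3+\frac1T\int_{0.94}^3V(r)\,r^2\,\mathrm dr
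<0.277-\frac{0.677}T .
\]
The integral is elementary and equals
$4(0.19391-0.38898-0.02209+0.04775)$ to the digits shown. The right side is
negative for $T\le2.4$. \done

Equation (\ref{curve}) has a simple meaning. The compressibility factor of the
monatomic fluid is $1+\rho h'(\rho)$ wherever $h$ is differentiable. So the
liquid branch of long chains approaches the Zeno line~\cite{Zeno} of the
monatomic fluid, on which this factor is one. The proved range of temperatures
extends to more than twice the monatomic critical temperature of
Ref.~\cite{WIH}.

The hypothesis $h_*<0$ is close to necessary. Suppose that $B_2>0$ and
$h(\rho)>0$ for all $\rho>0$. Choose $\rho_1$ with $f''>0$ on $[0,\rho_1]$, and
then $\rho_0<\rho_1/2$ with $f'(2\rho_0)<\inf_{\rho\ge\rho_1}h$. The tangent to
$f$ at any $\rho\le2\rho_0$ lies strictly below $f$ elsewhere. Adding the
convex function $N^{-1}\rho(\ln\rho-1)$ preserves this property. Hence the
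limiting pressure is continuously differentiable up to the density $2\rho_0$.
By Lemma 2, for every $N$, any jump that starts below $\rho_0$ must vanish as
$b\to\infty$.

\section{Discussions}

We have proved that chains of LJ particles condense through a first-order
transition below the Boyle temperature, and have identified both coexisting
densities. The limits in Eq.~(\ref{curve}) serve only to evaluate these
densities. The jump itself occurs at finite $N$ and finite $b$, where all
interactions have finite range.

The proof compares two surface costs. A gas-liquid interface has a cost bounded
below independently of $N$ (Lemma 3). A cut through a single phase can be
repaired at a much smaller cost by changing bonds (Lemma 5). The repair keeps
almost all particle positions, which is why correlations in the dense phase
never enter.

The result falls short of a proof of the findings of Ref.~\cite{WIH} in two
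ways. It does not cover $N=1$, since long bonds are what make the two costs so
different. It also gives no information on the critical point or on $\beta$ and
$\nu$, so Ising universality remains unproved for this system. In addition, the
thresholds $N_0$ and $b_0$ are not explicit, and $b_0$ depends on $N$. The word
``liquid'' here means the dense phase. We have not excluded crystalline order
in it, which is expected at low temperature.

Two further problems seem approachable. One is to remove the assumption of two
minimizers for short chains. The other is to find a bond length that works for
all large $N$ at once, which would need a repair that does not disturb whole
chains.

\end{document}
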